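\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\partial\bar\partial}
\newcommand{\diff}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Negative dependence in quantum Hele-Shaw flow]{Negative dependence and the sharp rate of condensation in quantum Hele-Shaw flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the planar Coulomb gas with inverse temperature $\beta\le2$ is strongly Rayleigh in every external field, and that its correlation measures grow with the number $N$ of particles. The range of $\beta$ is optimal. We use this to upgrade the weak-star limit theorem of Hedenmalm and Makarov to convergence in total variation, with the optimal exponent for each H\"older class of potentials and no assumption on the shape of the droplet. For nondegenerate $C^{2,1}$ potentials, the distance from the law of $n$ particles to the $n$-th power of the extremal measure is of exact order $\min\{1,n/\sqrt N\}$.
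\end{abstract}

\maketitle

\section{Introduction}

\noindent\textbf{A gas of $N$ charges in the plane.}
Hedenmalm and Makarov \cite{HM1} showed that the eigenvalues of a large random normal matrix condense, in the weak-star sense, on the droplet of a Hele-Shaw flow. We determine how fast this happens in total variation, and for how many particles at a time, at the determinantal temperature and at all higher ones.

Let $\beta>0$, and let $\mu$ be a positive measure on $\C$ with infinite support and finite moments. Put $\triangle(z_1,\dots,z_N)=\prod_{j<k}(z_j-z_k)$, and consider the probability measure
\begin{equation}\label{eq-Pi}
\diff\Pi_N=\frac1{Z_N[\mu]}\,|\triangle(z_1,\dots,z_N)|^\beta\,\diff\mu(z_1)\cdots\diff\mu(z_N).
\end{equation}
The law of $(z_1,\dots,z_n)$ is denoted by $\Pi_N^{(n)}$, and $\Gamma_N^{(n)}=\frac{N!}{(N-n)!}\Pi_N^{(n)}$ is the \emph{$n$-point correlation measure}.

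Next, fix $\tau>0$ and a real function $\Phi\in C^2(\C)$ with $\Phi(z)/\log|z|\to+\infty$ at infinity. With $\diff A$ for area measure, the \emph{gas in the potential $\Phi$} is the case
\begin{equation}\label{eq-mu}
\diff\mu=e^{-\beta m\Phi/2}\,\diff A,\qquad m=\frac{N-1}{\tau},\qquad N\ge2.
\end{equation}
The model of \cite{HM1} is $\beta=2$; the letter $\beta$ is used there for our $m$. Let $\check\Phi$ be the largest subharmonic minorant of $\Phi$ which is at most $2\tau\log|z|+O(1)$ at infinity. The \emph{droplet} $S=\{\check\Phi=\Phi\}$ is compact, and the \emph{extremal measure} is the probability measure
$$\diff\sigma=\frac1{4\pi\tau}\,1_S\,\Delta\Phi\,\diff A.$$

\medskip
\noindent\textbf{Condensation in total variation.}
The main theorem of \cite{HM1}, which builds on \cite{Joh} and \cite{EF}, says that $\Pi_N^{(n)}\to\sigma^{\otimes n}$ weak-star for fixed $n$. We use instead the distance $\|P-Q\|=\sup_E|P(E)-Q(E)|$. By $C^{2+\alpha}$ we mean $C^{2,\alpha}_{\rm loc}$ if $0<\alpha\le1$, and $C^{3,\alpha-1}_{\rm loc}$ if $1<\alpha\le2$.

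\begin{thm}\label{thm-I}
Let $0<\beta\le2$, and consider the gas in the potential $\Phi$.

{\rm(a)} For each fixed $n$, we have $\|\Pi_N^{(n)}-\sigma^{\otimes n}\|\to0$ as $N\to+\infty$.

{\rm(b)} If $\Phi\in C^{2+\alpha}$, where $0<\alpha\le2$, then
$$\big\|\Pi_N^{(n)}-\sigma^{\otimes n}\big\|\le C\,n\,N^{-\alpha/(2+\alpha)},\qquad 1\le n\le N.$$
For no $\alpha$ and $\beta$ can the exponent $\alpha/(2+\alpha)$ be increased.

{\rm(c)} If $\Phi\in C^{2,1}_{\rm loc}$ and $\Delta\Phi>0$ on $S$, then
$$1-e^{-cn/\sqrt N}\le\big\|\Pi_N^{(n)}-\sigma^{\otimes n}\big\|\le C\,\frac n{\sqrt N},\qquad1\le n\le N.$$
The positive constants $c,C$ depend only on $\beta,\tau,\Phi$.
\end{thm}

Thus, in case (c), $n$ particles are asymptotically independent with law $\sigma$ if and only if $n=o(\sqrt N)$. The droplet may be disconnected and its boundary may be singular. In (a) and (b), $\Delta\Phi$ may vanish or change sign in any manner; in particular, the bound $Cn/\sqrt N$ holds for \emph{every} potential of class $C^4$.

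For $\beta=2$, part (a) follows from Berman's $L^1$ convergence theorem for Bergman kernels \cite{Ber}. At that temperature, the boundary layer is known in fine detail when the potential and the boundary are regular \cite{HW,CW}. To our knowledge, (b) and (c) are new in the present generality even for $\beta=2$. For general $\beta$, weak-star convergence is proved in \cite{HM2}, and there are concentration estimates in weak metrics \cite{CHM} as well as local laws \cite{AS}. These do not see oscillations of the density at the scale of the particle spacing. At that scale, there are upper bounds with unspecified constants \cite{Tho,AT}, and Lebl\'e \cite{Leb} proved that the bulk limit points of the gas with constant background are translation invariant. The recent preprint of Boursier and Lebl\'e \cite{BL} on the fluid phase of that gas also concerns the range $0<\beta\le2$. We have seen only excerpts of it. Nothing from it is used here, but it may overlap with what our results say about the bulk of that model.

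\medskip
\noindent\textbf{Monotonicity of the flow.}
The name \emph{quantum Hele-Shaw flow} was chosen in \cite{HM1} because, for $\beta=2$ and fixed $\mu$, the correlation measures increase with $N$. The proof there uses determinants. Our second result, on which the first one rests, shows that the phenomenon does not depend on them. We write $\#E$ for the number of particles in the set $E$.

\begin{thm}\label{thm-II}
Let $0<\beta\le2$, and let $\mu$ be arbitrary in \eqref{eq-Pi}.

{\rm(a)} For every Borel partition $E_1,\dots,E_k$ of $\C$, the polynomial $\E\big[x_1^{\#E_1}\cdots x_k^{\#E_k}\big]$ does not vanish when $\re x_1,\dots,\re x_k>0$.

{\rm(b)} For $1\le n\le N$, we have
$$\Gamma_N^{(n)}\le\big(\Gamma_N^{(1)}\big)^{\otimes n},\qquad \Gamma_N^{(n)}\le\Gamma_{N+1}^{(n)}.$$

\noindent For each $\beta>2$, both inequalities in {\rm(b)} fail for Gaussian $\mu$ and suitable $n,N$.
\end{thm}

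Part (a) is the \emph{strong Rayleigh property} of Borcea, Br\"and\'en and Liggett \cite{BBL}. As $\mu$ may live on a line or a circle, the theorem includes the classical $\beta$-ensembles with $\beta\le2$. The case $\beta=2$ is well known \cite{COSW,BBL}, and the case of $\beta=1$ on the real line follows from a theorem of Purbhoo \cite{Pur}. For general $\beta\le2$, the theory of Lorentzian polynomials \cite{ALOV,BH} gives $\Gamma_N^{(2)}\le2\,(\Gamma_N^{(1)})^{\otimes2}$. Our applications require the constant $1$.

We prove Theorem \ref{thm-II} in Section \ref{sec2}, by a maximum principle in which $\beta$ serves as time and the positions of the sites are among the variables. In Section \ref{sec3}, we compare the gas with a gas on a small sphere, whose density is known by symmetry. Section \ref{sec4} controls the boundary layer of the droplet, and Section \ref{sec5} completes the proof of Theorem \ref{thm-I}.

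We do not know whether Theorem \ref{thm-I} remains true for $\beta>2$. The last assertion of Theorem \ref{thm-II} shows that a different method would be needed.

\section{Quantum Hele-Shaw flow and stable polynomials}\label{sec2}

\noindent\textbf{Finitely many sites.}
Given distinct points $a_1,\dots,a_s\in\C$ and $0\le N\le s$, put
\begin{equation}\label{eq-P}
P(x)=\sum_{\substack{I\subset\{1,\dots,s\}\\|I|=N}}\ \prod_{\substack{j,k\in I\\j<k}}|a_j-a_k|^\beta\ \prod_{j\in I}x_j .
\end{equation}

\begin{thm}\label{thm-stable}
If $0<\beta\le2$, then $P(x)\ne0$ whenever $\re x_1,\dots,\re x_s>0$.
\end{thm}

The geometry of the plane enters through the next lemma. In the limit $\eta=0$, it says that an equilibrium stress $W$ with at most one positive eigenvalue satisfies $\sum W_{jk}\log|a_j-a_k|\ge0$.

\begin{lem}\label{lem-stress}
Let $\Lambda\ge1$ and $0<\eta\le\frac14$, and suppose that $\big|\log|a_j-a_k|\big|\le\Lambda$ for $j\ne k$. Let $W$ be a real symmetric $s\times s$ matrix with zero diagonal and $|W_{jk}|\le C_0$. Assume that
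\begin{equation}\label{eq-equil}
\sum_{k:\,k\ne j}\frac{W_{jk}}{a_j-a_k}=0,\qquad j=1,\dots,s,
\end{equation}
and that for some $q\in\R^s$, we have $v^TWv\le\eta|v|^2$ for all real $v\perp q$. Then
$$\sum_{j<k}W_{jk}\log|a_j-a_k|\ge-C\eta\Big(\Lambda+\log\frac1\eta\Big),\qquad C=C(s,C_0).$$
\end{lem}

\begin{proof}
We may assume that $a_1=0$. Let $X=X(t)$ be the vector with entries $X_j=1/(t-a_j)$. By partial fractions and \eqref{eq-equil},
$$X^TWX=2\sum_j\frac1{t-a_j}\sum_{k:\,k\ne j}\frac{W_{jk}}{a_j-a_k}=0.$$
Letting $t\to\infty$, we see that $\sum_{j,k}W_{jk}=0$. Put $F(t)=X^TW\bar X$, which is real. For every real $\vartheta$, the vector $v=\re(e^{i\vartheta}X)$ satisfies $v^TWv=\frac12F(t)$, because $X^TWX=0$. We can choose $\vartheta$ so that $v\perp q$. Hence
\begin{equation}\label{eq-F}
F(t)\le2\eta\sum_j|t-a_j|^{-2}.
\end{equation}
On the other hand, for $a\ne b$ we have the classical formula
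$$\int_{|t|<R}\frac{\diff A(t)}{(t-a)\overline{(t-b)}}=2\pi\log\frac R{|a-b|}+o(1),\qquad R\to+\infty.$$
As the entries of $W$ sum to zero, it gives
$$\int_\C F\,\diff A=-4\pi\sum_{j<k}W_{jk}\log|a_j-a_k|.$$
For $|t|>e^\Lambda/\eta$, the same cancellation gives $|F|\le Ce^\Lambda|t|^{-3}$. For $|t-a_j|<\eta e^{-\Lambda}$, we have $|F|\le Ce^\Lambda/|t-a_j|$, since the diagonal of $W$ vanishes. These regions contribute $O(\eta)$ to the integral. By \eqref{eq-F}, the rest of the plane contributes at most $C\eta(\Lambda+\log\frac1\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
We use induction on $s$, for all $N$, $\beta$ and $a=(a_1,\dots,a_s)$ at once. The cases $N=0$ and $N=s$ are trivial, so let $1\le N\le s-1$.

\smallskip
\emph{Step 1: a bounded phase.} Write $P=P_0+P_1$, where $P_1$ consists of the terms with $s\in I$. Then $P_0$ is of the form \eqref{eq-P} with $s-1$ sites. So is $P_1/x_s$, in the variables $|a_j-a_s|^\beta x_j$. By the induction hypothesis, neither $P_0$ nor $P_1$ vanishes on the product of the right half-planes. There, $\log P_\nu$ ($\nu=0,1$) has a holomorphic branch which is real for positive $x$, and it depends smoothly on $\beta$ and $a$. The polynomial $t\mapsto P_\nu(\re x+it\im x)$ has degree at most $N$ and no zeros in $[0,1]$, so that
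\begin{equation}\label{eq-arg}
|\im\log P_\nu|\le N\pi .
\end{equation}
Write $x_j=e^{h_j+i\theta_j}$, and fix the angles $\theta_j\in(-\frac\pi2,\frac\pi2)$. By \eqref{eq-arg} and the interior estimates for holomorphic functions with bounded imaginary part, the first and second derivatives of $\log P_\nu$ in $h$ are bounded, uniformly in $\beta$, $h$ and $a$. We consider the bounded function
$$J(\beta,h,a)=\im\,(\log P_1-\log P_0),$$
and claim that
\begin{equation}\label{eq-claim}
|J|\le J_*:=\frac\pi2+|\theta_s|.
\end{equation}
Since $J_*<\pi$, this implies $P_1/P_0\ne-1$, and hence the theorem.

\smallskip
\emph{Step 2: the case $\beta=2$.} Let $v_j=(1,a_j,\dots,a_j^{N-1})^T$ and $H=\sum_{j<s}x_jv_jv_j^*$. By the Cauchy--Binet formula, $P_0=\det H$ and $P=\det(H+x_sv_sv_s^*)$. Thus $P_1/P_0=x_s\,v_s^*H^{-1}v_s$. As $s-1\ge N$, the matrix $H+H^*$ is positive definite, whence $\re(v_s^*H^{-1}v_s)>0$. Continuing the argument from positive $x$, we obtain \eqref{eq-claim}.

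\smallskip
\emph{Step 3: an almost extremal configuration.} Replacing $\theta$ by $-\theta$ changes the sign of $J$, so it suffices to prove that $J\le J_*$. Suppose that this fails for some $\beta_0\in(0,2)$. Choose $\delta>0$ so small that the supremum of $G=J-\delta(2-\beta)$, over $\beta\in[\beta_0,2]$ and all $h,a$, exceeds $J_*$. Put
$$l_{jk}=\log|a_j-a_k|,\qquad\Lambda=\Big(1+\sum_jh_j^2+\sum_{j<k}l_{jk}^2\Big)^{1/2}.$$
Modulo translations of $a$, the sublevel sets of $\Lambda$ are compact. Hence $G-\eps\Lambda$ attains its maximum for each $\eps>0$. From now on, everything is evaluated at a maximum point. As $\eps\to0$, the maximum value tends to $\sup G$, so that
\begin{equation}\label{eq-pen}
\eps\Lambda\to0,\qquad G\to\sup G>J_* .
\end{equation}
By Step 2, $\beta<2$ when $\eps$ is small. We may therefore increase $\beta$, and find that
\begin{equation}\label{eq-contra}
\partial_\beta J\le-\delta .
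\end{equation}

\smallskip
\emph{Step 4: the remaining extremality conditions.} Let $\xi\in\{0,1\}^s$ be the indicator vector of $I$. Let $\langle\cdot\rangle_\nu$ denote the average over $I$ whose complex weights are the terms of $P_\nu$ divided by $P_\nu$. Put
$$y^\nu=\langle\xi\rangle_\nu,\qquad V_{jk}=\im\big(\langle\xi_j\xi_k\rangle_1-\langle\xi_j\xi_k\rangle_0\big).$$
These quantities are uniformly bounded, by Step 1. Since $\xi_j^2=\xi_j$, differentiation gives
\begin{gather*}
\partial_{h_j}J=V_{jj}=\im(y^1_j-y^0_j),\qquad
\partial_{h_j}\partial_{h_k}J=V_{jk}-\im\big(y^1_jy^1_k-y^0_jy^0_k\big),\\
\partial_\beta J=\sum_{j<k}V_{jk}l_{jk},\qquad
\frac{\partial J}{\partial a_j}=\frac\beta2\sum_{k:\,k\ne j}\frac{V_{jk}}{a_j-a_k}.
\end{gather*}
At the maximum point, $|\partial_{h_j}J|\le\eps$, and the Hessian of $J$ in $h$ is at most $\eps$ times the identity. Let $q=\im y^0$. For real $v\perp q$, the number $v\cdot y^0$ is real, while $\im(v\cdot y^1)=O(\eps|v|)$. Consequently,
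$$v^TVv\le\eps|v|^2+\im\big[(v\cdot y^1)^2-(v\cdot y^0)^2\big]\le C\eps|v|^2.$$
Define $W_{jj}=0$, and $W_{jk}=V_{jk}-\eps l_{jk}/(\beta\Lambda)$ for $j\ne k$. Then $W-V=O(\eps)$, and the equations $\partial(J-\eps\Lambda)/\partial a_j=0$ are exactly \eqref{eq-equil}. Lemma \ref{lem-stress} applies with $\eta=C\eps$, and yields
$$\partial_\beta J\ge\sum_{j<k}W_{jk}l_{jk}\ge-C\eps\Big(\Lambda+\log\frac1\eps\Big).$$
By \eqref{eq-pen}, the right hand side tends to $0$. This contradicts \eqref{eq-contra}.
\end{proof}

\noindent\textbf{A substitute for the reproducing kernel.}
From here on, $0<\beta\le2$ unless otherwise stated. We call $\mu$ \emph{$N$-admissible} if its support is infinite and $\int(1+|z|)^{\beta(N-1)}\diff\mu<+\infty$; this suffices for \eqref{eq-Pi} to make sense. The density of $\Gamma_N^{(n)}$ with respect to $\mu^{\otimes n}$ is the continuous function
$$K^{(n)}_{N,\mu}(z_1,\dots,z_n)=\frac{N!}{(N-n)!\,Z_N[\mu]}\int|\triangle(z_1,\dots,z_N)|^\beta\,\diff\mu(z_{n+1})\cdots\diff\mu(z_N).$$
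We abbreviate $K_{N,\mu}=K^{(1)}_{N,\mu}$. For $\beta=2$, this is the diagonal of the reproducing kernel for the polynomials of degree less than $N$. With $\diff\mu_a=|z-a|^\beta\diff\mu(z)$ and $Z_0=1$, the definitions give
\begin{gather}
K_{N,\mu}(a)=N\,Z_{N-1}[\mu_a]/Z_N[\mu],\qquad K_{N,c\mu}=K_{N,\mu}/c,\label{eq-KZ}\\
K^{(n)}_{N,\mu}(a,z_2,\dots,z_n)=K_{N,\mu}(a)\,K^{(n-1)}_{N-1,\mu_a}(z_2,\dots,z_n)\prod_{j=2}^n|z_j-a|^\beta.\label{eq-palm}
\end{gather}

\begin{prop}\label{prop-mono}
Let $\mu$ be $N$-admissible. Then, for all $z,a\in\C$:

{\rm(a)} $|z-a|^\beta K_{N-1,\mu_a}(z)\le K_{N,\mu}(z)$, if $N\ge2$;

{\rm(b)} $K_{N-1,\mu}(z)\le K_{N,\mu}(z)$, if $N\ge2$;

{\rm(c)} $K_{N,\omega}(z)\le K_{N,\mu}(z)$, if $\omega\ge\mu$ is $N$-admissible;

{\rm(d)} if $1\le M\le N$, if $\omega$ is $M$-admissible, and if $p\not\equiv0$ is a polynomial of degree at most $N-M$ with $|p|^\beta\mu\le\omega$, then
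$$K_{N,\mu}(z)\ge|p(z)|^\beta K_{M,\omega}(z).$$
\end{prop}

\begin{proof}
As $P$ is homogeneous, Theorem \ref{thm-stable} shows that it is \emph{stable}: it has no zeros with all $\im x_j>0$. A real stable polynomial which is affine in each variable satisfies
$$P\,\partial_j\partial_kP\le\partial_jP\,\partial_kP\quad\text{on }\R^s;$$
see \cite[Theorem 5.6]{Br}. For the measure $\sum x_j\delta_{a_j}$, with $x_j\ge0$ and at least $N$ atoms, we have $Z_N=N!\,P(x)$, $K_N(a_j)=\partial_jP/P$, and $K^{(2)}_N(a_j,a_k)=\partial_j\partial_kP/P$. Since sites of weight zero may be added, such measures satisfy
\begin{equation}\label{eq-ray}
K^{(2)}_{N,\mu}(a,z)\le K_{N,\mu}(a)\,K_{N,\mu}(z),\qquad a,z\in\C.
\end{equation}
Now approximate the finite measure $(1+|z|)^{\beta(N-1)}\mu$ weakly by finitely supported measures. The function $|\triangle|^\beta\prod_j(1+|z_j|)^{-\beta(N-1)}$ is bounded and continuous, so $Z_N$ and $K_N^{(n)}$ converge, and \eqref{eq-ray} holds for $\mu$. By \eqref{eq-palm}, this is (a).

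To get (b), write the left hand side of (a) as $|1-z/a|^\beta K_{N-1,|a|^{-\beta}\mu_a}(z)$, and let $a\to\infty$. For (c), which is obvious if $N=1$, put $\mu^t=\mu+t(\omega-\mu)$. By \eqref{eq-KZ} and (a),
$$\frac{\diff}{\diff t}\log K_{N,\mu^t}(z)=\int\Big(|w-z|^\beta K_{N-1,(\mu^t)_z}(w)-K_{N,\mu^t}(w)\Big)\,\diff(\omega-\mu)(w)\le0.$$
Finally, applying (a) to each zero of $p$, we get $K_{N,\mu}\ge|p|^\beta K_{N-\deg p,\,|p|^\beta\mu}$. Then (b) and (c) give (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-II}]
The polynomial in (a) is $Z_N[\sum x_l1_{E_l}\mu]/Z_N[\mu]$. Approximate each $1_{E_l}\mu$ by finitely supported measures, as above. By Theorem \ref{thm-stable}, the approximating polynomials have no zeros in the product of the right half-planes. The limit equals $1$ at $(1,\dots,1)$, so Hurwitz's theorem gives (a). The two inequalities in (b) follow from \eqref{eq-palm} by induction on $n$, using parts (a) and (b) of Proposition \ref{prop-mono}, respectively. Their failure for $\beta>2$ is shown in the example at the end of the paper.
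\end{proof}

\section{Peak polynomials and the spherical ensemble}\label{sec3}

\noindent\textbf{A gas of known density.}
For $\delta>0$ and a positive integer $M$, let
\begin{equation}\label{eq-sphere}
\diff\omega=\big(1+|\zeta|^2/\delta^2\big)^{-\beta T/2}\diff A(\zeta),\qquad T=M-1+\frac4\beta.
\end{equation}
This measure is $M$-admissible. Under stereographic projection, the corresponding law $\Pi_M$ has, with respect to spherical area, a density proportional to the product of the $\beta$-th powers of the chordal distances. It is thus rotation invariant, and each particle is uniformly distributed on the sphere. In particular,
\begin{equation}\label{eq-Ksphere}
K_{M,\omega}(0)=\frac M{\pi\delta^2}.
\end{equation}

\medskip
\noindent\textbf{The local lower bound.}
We transfer \eqref{eq-Ksphere} to other weights by Proposition \ref{prop-mono}(d). For $\beta=2$, comparison of Christoffel functions is a classical device (see \cite{Lub}). The polynomial $p$ comes from the usual $\bar\partial$-construction of peak functions, with the obstacle function in the weight, as in \cite{Ber,AHM}. We write $\D$ for the open unit disk, $D(z,r)$ for other disks, and $\dd=\frac14\Delta$.

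\begin{prop}\label{prop-local}
Let $\phi\in C^2(\C)$, and let $\diff\mu=e^{-\beta\phi/2}\diff A$ be $N$-admissible. Let $\psi\le\phi$ be a subharmonic function of class $C^{1,1}_{\rm loc}$ with $\psi\le(N-1)\log(1+|\zeta|^2)+O(1)$. Suppose that for some $L>0$, $C_0\ge1$, and some holomorphic polynomial $q$:

{\rm(i)} $\psi=\phi$ and $\dd\phi\ge L/4$ on $\D$;

{\rm(ii)} $\dd\psi\le C_0L(1+|\zeta|)^2$ almost everywhere on $\C$;

{\rm(iii)} $\big|\phi-\re q-L|\zeta|^2\big|\le|\zeta|^2+\frac L4|\zeta|^4$ on $\D$.

\noindent Then $K_{N,\mu}(0)\,e^{-\beta\phi(0)/2}\ge(L-C)/\pi$, where $C$ depends only on $\beta$ and $C_0$.
\end{prop}

\begin{proof}
We may assume that $L$ is large in terms of $\beta$ and $C_0$. Write $x=|\zeta|^2$. Let $\kappa=\frac L4x$ for $x\le1$, and $\kappa=\frac L4(1+\log x)$ for $x>1$; note that $\kappa\ge\frac L4\log(1+x)$. The function $v=\psi-\kappa$ is subharmonic by (i), and by (iii),
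\begin{equation}\label{eq-v}
\tfrac L2x-1\le v-\re q\le Lx+1\quad\text{on }\D.
\end{equation}
Fix $\chi\in C_c^\infty(\D)$ with $\chi=1$ on $D(0,\frac12)$. H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} says that for subharmonic $\varphi$, the equation $\bar\partial u=g$ has a solution with $\int|u|^2e^{-\varphi}(1+x)^{-2}\diff A\le\int|g|^2e^{-\varphi}\diff A$. We take $\varphi=v+2\log x$ and $g=e^{q/2}\bar\partial\chi$. By \eqref{eq-v},
\begin{equation}\label{eq-hor}
\int_\C\frac{|u|^2e^{-v}}{x^2(1+x)^2}\,\diff A\le Ce^{-L/8}.
\end{equation}
The function $p=\chi e^{q/2}-u$ is entire, and $u/\zeta^2$ is holomorphic in $D(0,\frac12)$ by \eqref{eq-hor}. In particular, $|p(0)|^2e^{-\phi(0)}=1$.

Let $t=L^{-1/2}(1+|\zeta|)^{-1}$. On $D(\zeta,t)$, we have $\dd v\le4C_0t^{-2}$. So if $F$ is holomorphic there, the function $|F(w)|^2\exp(-v(w)+4C_0|w-\zeta|^2/t^2)$ is subharmonic, and
\begin{equation}\label{eq-submean}
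|F(\zeta)|^2e^{-v(\zeta)}\le CL(1+x)\int_{D(\zeta,t)}|F|^2e^{-v}\diff A.
\end{equation}
For $x\le\frac1{16}$, we take $F=u/\zeta^2$. By \eqref{eq-v} and \eqref{eq-hor}, $|u|^2e^{-\re q}\le CLe^{-L/16}x^2\le x^2$. Together with (iii), this gives
\begin{equation}\label{eq-near}
|p|^2e^{-\phi}\le(1+x)^2e^{\re q-\phi}\le\exp\Big(-(L-3)x+\frac L4x^2\Big),\qquad x\le\tfrac1{16}.
\end{equation}
For $x\ge\frac1{16}$, we take $F=p$. By \eqref{eq-v} and \eqref{eq-hor}, the integral in \eqref{eq-submean} is at most $C(1+x)^4$, so that
\begin{equation}\label{eq-far}
|p|^2e^{-\phi}\le|p|^2e^{-\psi}\le CL(1+x)^5e^{-\kappa}\le(1+x)^{-L/5},\qquad x\ge\tfrac1{16}.
\end{equation}
In view of the growth of $\psi$, it follows that $p$ is a polynomial of degree at most $N-1-L/5$.

Put $\delta=1/100$. Then $\delta^2\log(1+x/\delta^2)$ is at most $x-x^2/2$ for $x\le\frac1{16}$, and at most $\frac15\log(1+x)$ for $x\ge\frac1{16}$. Let $M$ be the largest integer for which $T=M-1+4/\beta\le\delta^2(L-3)$. As $L$ is large, $1\le M\le1+L/5$, so that $\deg p\le N-M$. By \eqref{eq-near} and \eqref{eq-far},
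$$|p|^2e^{-\phi}\le(1+x/\delta^2)^{-T}\quad\text{on }\C.$$
In other words, $|p|^\beta\mu\le\omega$, with $\omega$ as in \eqref{eq-sphere}. Proposition \ref{prop-mono}(d) and \eqref{eq-Ksphere} now give
$$K_{N,\mu}(0)\,e^{-\beta\phi(0)/2}\ge\frac M{\pi\delta^2}\ge\frac1\pi\Big(L-3-\frac4{\beta\delta^2}\Big).\qedhere$$
\end{proof}

\section{The obstacle problem and the boundary layer}\label{sec4}

\noindent\textbf{The area of the layer.}
We put
$$f=\dd\Phi,\qquad d(z)=\dist(z,\C\setminus S).$$
We recall from \cite[Section 4]{HM1} that $\check\Phi\in C^{1,1}_{\rm loc}$, that $f\ge0$ on $S$, and that $\dd\check\Phi=f1_S$ almost everywhere. The following is a variant of Caffarelli's estimate for the size of a free boundary (see \cite{Caf}). The area of a set $E$ is written $|E|$.

\begin{lem}\label{lem-layer}
Let $u\ge0$ be of class $C^{1,1}$ on $D(0,8)$, with $u(0)=0$ and $\dd u=g1_{\{u>0\}}$. Suppose that $\frac12\le g\le2$ and that $g$ has modulus of continuity $\varpi$. Then, with an absolute constant $C$,
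$$\big|\{z\in\D:\ u(z)=0,\ \dist(z,\{u>0\})<t\}\big|\le C\,(t+\varpi(t)),\qquad0<t\le1.$$
\end{lem}

\begin{proof}
Since $u\ge0$, $u(0)=0$ and $|\Delta u|\le8$, Harnack's inequality and the interior gradient estimate give $|\nabla u|\le C$ on $D(0,4)$. On $D(0,3)$, let $u_t(z)=\max_{|h|\le t}u(z+h)$. This function is subharmonic, and $0\le u_t-u\le Ct$. Near a point of the open set $U=\{u_t>0\}$, it is a supremum of translates of $u$ which are positive in a common neighborhood of that point. Each of these has $\dd u(\cdot+h)\ge g-\varpi(t)$ there. Hence $\dd u_t\ge(g-\varpi(t))1_U$ in the sense of measures. Take a fixed $\chi\in C_c^\infty(D(0,3))$ with $\chi\ge0$ and $\chi=1$ on $\D$. As $\{u>0\}\subset U$,
$$\int\chi\,\big(g1_{U\cap\{u=0\}}-\varpi(t)\big)\,\diff A\le\int(u_t-u)\,\dd\chi\,\diff A\le Ct.$$
The set in the lemma is contained in $U\cap\{u=0\}$.
\end{proof}

The lemma applies to a rescaling of $\Phi-\check\Phi$ near any point of $S$ where $f>0$. Letting $t\to0$, we find that for every $\Phi\in C^2$,
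\begin{equation}\label{eq-null}
\big|\partial S\cap\{f>0\}\big|=0.
\end{equation}

\medskip
\noindent\textbf{A local length scale.}
For the rest of this section, $\Phi\in C^{2+\alpha}$ and $\gamma=\min\{\alpha,1\}$. Let $B$ be a closed disk which contains all points within distance $1$ of $S$. On $B_+=B\cap\{f>0\}$, we define $\ell$ by
\begin{equation}\label{eq-ell}
\frac1\ell=C_*\Big(f^{-1/\alpha}+\frac{|\nabla f|}f\Big),
\end{equation}
where the gradient term is omitted if $\alpha\le1$. Put $S_+=S\cap B_+$.

\begin{lem}\label{lem-scale}
If the constant $C_*$ is large enough, then $\ell\le\frac18$, and the following holds for $z\in S_+$, with $\ell=\ell(z)$.

{\rm(a)} For $w,w'\in D(z,8\ell)$, we have $|f(w)-f(w')|\le\frac1{16}f(z)\,(|w-w'|/\ell)^\gamma$. In particular, $\frac12\le f(w)/f(z)\le2$. Moreover, $\ell(w)$ is comparable to $\ell(z)$.

{\rm(b)} There is a holomorphic polynomial $q_z$ such that
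$$\big|\Phi(z+w)-\re q_z(w)-f(z)|w|^2\big|\le\tfrac14f(z)\,\ell^{-\gamma}|w|^{2+\gamma},\qquad|w|\le\ell.$$

{\rm(c)} For $w\in S$, we have $f(w)\le Cf(z)(1+|w-z|/\ell)^2$.
\end{lem}

\begin{proof}
By definition, $\ell^\alpha\le C_*^{-\alpha}f(z)$. For $\alpha\le1$, all assertions follow from this, from the H\"older continuity of $f$, and from Taylor's formula with remainder $O(|w|^{2+\alpha})$.

For $\alpha>1$, we also have $\ell|\nabla f(z)|\le f(z)/C_*$. On $D(z,8\ell)$,
$$|\nabla f(w)-\nabla f(z)|\le C\ell^{\alpha-1}\le C\min\big\{C_*^{-\alpha}f(z)/\ell,\ f(z)^{1-1/\alpha}\big\}.$$
The first of these bounds gives the estimate for $f$ in (a), and the second then gives the comparability of $\ell(w)$ and $\ell(z)$. The only non-harmonic terms in the cubic Taylor polynomial of $\Phi$ are $f(z)|w|^2+\re(\partial f(z)\,w^2\bar w)$, and the remainder is $O(\ell^{\alpha-1}|w|^3)$ for $|w|\le\ell$. This gives (b). Part (c) follows from $f(w)\le f(z)+|\nabla f(z)||w-z|+C|w-z|^\alpha$.
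\end{proof}

We introduce the functions
$$\lambda=mf\ell^2,\qquad\Psi=mf\min\{1,\lambda^{-\gamma/2}\}$$
on $B_+$. Up to a constant, $\lambda(z)$ is the number of particles that fit in $D(z,\ell(z))$. Let $B_0\subset B_+$ be the union of the disks $D(z,\ell(z))$, $z\in S_+$.

\begin{prop}\label{prop-sum}
We have
$$\int_{S_+}\min\{mf,d^{-2}\}\,\diff A\le C\int_{B_0}\Psi\,\diff A\le C\,m^{1-\alpha/(2+\alpha)}.$$
If $f>0$ on $S$, then the last bound may be replaced by $Cm^{1-\gamma/2}$.
\end{prop}

\begin{proof}
Let $z\in S_+$, $\ell=\ell(z)$ and $\lambda=\lambda(z)$. We apply Lemma \ref{lem-layer} to the function $u(\zeta)=(\Phi-\check\Phi)(z+\ell\zeta)/(f(z)\ell^2)$. By Lemma \ref{lem-scale}(a), the part of $S\cap D(z,\ell)$ where $d<t\ell$ has area at most $Ct^\gamma\ell^2$; for $t>1$ this is trivial. Since $\gamma<2$, integration with respect to $t$ gives
$$\int_{S\cap D(z,\ell)}\min\{mf,d^{-2}\}\,\diff A\le C\lambda\min\{1,\lambda^{-\gamma/2}\}\le C\int_{D(z,\ell/5)}\Psi\,\diff A.$$
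By Vitali's covering lemma, there are disjoint disks $D(z_i,\ell(z_i)/5)$, $z_i\in S_+$, whose fivefold dilates cover $S_+$. Summation gives the first inequality.

If $f>0$ on $S$, then $f$ and $\ell$ are bounded below on $B_0$, and $\Psi\le Cm^{1-\gamma/2}$ there. In general, put $f_0=m^{-\alpha/(2+\alpha)}$. Where $f\le f_0$, we have $\Psi\le mf_0$. Now suppose that $f>f_0$. If $\alpha\le1$, then by \eqref{eq-ell},
$$\Psi\le Cm\,(mf)^{-\alpha/2}\le Cm\,(mf_0)^{-\alpha/2}=Cmf_0.$$
If $1<\alpha\le2$, then, as $\frac12-\frac1\alpha\le0$ and $m^{-1/2}f_0^{1/2-1/\alpha}=f_0$,
$$\Psi\le Cm^{1/2}f^{1/2-1/\alpha}\big(1+|\nabla f^{1/\alpha}|\big)\le Cmf_0\big(1+|\nabla f^{1/\alpha}|\big).$$
It remains to see that $\nabla f^{1/\alpha}$ is integrable on $B_+$. This is known (see \cite{GG}), and the argument is short. Let $g$ be the restriction of $f$ to a chord of $B$, and let $I$ be a component of $\{g'\ne0\}$. If $g'$ vanishes at an endpoint of $I$, then $g$ is monotone on $I$ with oscillation at most $C|I|^\alpha$, so the variation of $g_+^{1/\alpha}$ on $I$ is at most $C|I|$. Otherwise $I$ is the whole chord, and the variation is at most $\sup|g|^{1/\alpha}$. Thus $g_+^{1/\alpha}$ has uniformly bounded variation, and we integrate over the horizontal and vertical chords.
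\end{proof}

\section{The rate of condensation}\label{sec5}

\noindent\textbf{Upper bounds for the distance.}
Let $\mu$ be given by \eqref{eq-mu}, and let $\rho_N=K_{N,\mu}\,e^{-\beta m\Phi/2}$ be the density of $\Gamma_N^{(1)}$ with respect to area. Since $\Pi_N^{(1)}$ and $\sigma$ are both probability measures, and $N\diff\sigma=\frac{mf}\pi1_S\,\diff A+\diff\sigma$, we have
\begin{equation}\label{eq-defect}
\big\|\Pi_N^{(1)}-\sigma\big\|\le\frac1N+\frac1N\int_S\Big(\frac{mf}\pi-\rho_N\Big)_+\diff A.
\end{equation}
So we only need to estimate $\rho_N$ from below, and only on the droplet.

Let $z$ be an interior point of $S$ with $f(z)>0$, and let $0<r\le d(z)$. We shall apply Proposition \ref{prop-local} with
$$\phi(\zeta)=m\Phi(z+r\zeta),\qquad\psi(\zeta)=m\check\Phi(z+r\zeta),\qquad L=mf(z)r^2.$$
The function $\psi$ has the required growth, since $m\tau=N-1$. When (i)--(iii) hold, the conclusion reads
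\begin{equation}\label{eq-rho}
\rho_N(z)\ge\frac{mf(z)}\pi\Big(1-\frac CL\Big).
\end{equation}

\begin{prop}\label{prop-point}
If $\Phi\in C^{2+\alpha}$, then on $S_+$,
$$\rho_N\ge\frac{mf}\pi-C\,\Psi-C\min\{mf,d^{-2}\}.$$
\end{prop}

\begin{proof}
Fix $z\in S_+$. The assertion is trivial if $\lambda<1$ or $d=0$. Otherwise, choose $r$ so that $L=\min\{mfd^2,\lambda^{\gamma/2}\}$. Then $r\le d$, and $(r/\ell)^2=L/\lambda\le1$. Conditions (i) and (ii) follow from parts (a) and (c) of Lemma \ref{lem-scale}, with $C_0$ independent of $z$ and $N$. By part (b), the left hand side of (iii) is at most
$$\tfrac14L\,(L/\lambda)^{\gamma/2}|\zeta|^{2+\gamma}\le\tfrac14\big(|\zeta|^2\big)^{1-\gamma/2}\big(L|\zeta|^4\big)^{\gamma/2}\le\tfrac14\big(|\zeta|^2+L|\zeta|^4\big).$$
So \eqref{eq-rho} holds. Together with $\rho_N\ge0$, it gives the assertion.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm-I}]
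By Theorem \ref{thm-II}(b), we have
$$\big(\Pi_N^{(1)}\big)^{\otimes n}\ge\prod_{j=0}^{n-1}\Big(1-\frac jN\Big)\,\Pi_N^{(n)}.$$
The distance between $\Pi_N^{(n)}$ and $(\Pi_N^{(1)})^{\otimes n}$ is therefore at most $\min\{1,n^2/N\}\le n/\sqrt N$. Hence
$$\big\|\Pi_N^{(n)}-\sigma^{\otimes n}\big\|\le\frac n{\sqrt N}+n\,\big\|\Pi_N^{(1)}-\sigma\big\|,$$
and it is enough to treat $n=1$. The upper bounds in (b) and (c) now follow from \eqref{eq-defect} and Propositions \ref{prop-point} and \ref{prop-sum}.

For (a), fix an interior point $z$ of $S$ with $f(z)>0$. Fix also $L>0$, so that $r\to0$ as $N\to+\infty$. For large $N$, conditions (i)--(iii) hold with $C_0=\max_Sf/f(z)$, by Taylor's formula for $C^2$ functions. We let $N\to+\infty$ and then $L\to+\infty$ in \eqref{eq-rho}, and obtain $\liminf\rho_N(z)/m\ge f(z)/\pi$. By \eqref{eq-null}, this holds almost everywhere on $S$. Dominated convergence in \eqref{eq-defect} finishes the proof.
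\end{proof}

\noindent\textbf{Lower bounds for the distance.}
The function $K_{N,\mu}$ is an integral of $\beta$-th powers of moduli of polynomials. Its logarithm is therefore subharmonic, and
\begin{equation}\label{eq-logsub}
\Delta\log\rho_N\ge-2\beta mf.
\end{equation}
This prevents $\rho_N$ from following abrupt changes of $\sigma$.

\begin{lem}\label{lem-jensen}
Let $F>0$ be continuous on $D(0,3)$, with $\Delta\log F\ge-C_1$ and $\int F\,\diff A\le C_1$. Suppose that $F(\zeta_0)\ge1/C_1$ for some $\zeta_0\in\D$. Then $\int_EF\,\diff A\ge c$ for every $E\subset\D$ with $|E|\ge1/C_1$, where $c>0$ depends only on $C_1$.
\end{lem}

\begin{proof}
The sub-mean value property gives $\int_{D(\zeta_0,2)}\log F\,\diff A\ge-C$. As $\log F\le F$, it follows that $\int_E\log F\,\diff A\ge-C-C_1$. Now apply Jensen's inequality on $E$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm-I}{\rm(c)}]
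We first show that
\begin{equation}\label{eq-out}
\int_{\C\setminus S}\rho_N\,\diff A\ge c\sqrt N.
\end{equation}
Since $\rho_N>0$ everywhere, we may assume that $N$ is large. Let $t=R/\sqrt N$, where the constant $R$ is so large that Proposition \ref{prop-point} gives $\rho_N\ge cN$ wherever $d\ge t$. By \eqref{eq-null}, $S$ contains a disk. Hence there are $k\asymp\sqrt N$ horizontal lines, at mutual distances at least $20t$, each of which contains a point $z_i$ with $d(z_i)=t$. Pick $w_i\in\partial S$ with $|w_i-z_i|=t$.

The function $u=\Phi-\check\Phi\ge0$ satisfies $\Delta u\ge c$ on the part of $\{u>0\}$ near $S$. The standard nondegeneracy lemma \cite{Caf} then gives $\sup_{D(w_i,t)}u\ge ct^2$. Moreover, $|\nabla u|\le Ct$ on $D(w_i,2t)$, since $u\in C^{1,1}_{\rm loc}$ and $\nabla u(w_i)=0$. So $D(z_i,3t)\setminus S$ contains a disk $E_i$ of radius $ct$.

The disks $D(z_i,9t)$ are disjoint. By the upper bound already proved,
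$$\sum_i\int_{D(z_i,9t)}\rho_N\,\diff A\le CNkt^2+N\big\|\Pi_N^{(1)}-\sigma\big\|\le Ck.$$
Thus at least half of the terms on the left are bounded by a constant. For these indices, \eqref{eq-logsub} allows us to apply Lemma \ref{lem-jensen} to $F(\zeta)=9t^2\rho_N(z_i+3t\zeta)$, and we get $\int_{E_i}\rho_N\,\diff A\ge c$. This proves \eqref{eq-out}.

Let $Y=\#(\C\setminus S)$. By Theorem \ref{thm-II}(a) and homogeneity, all zeros of the polynomial $\E\,x^Y$ lie in $(-\infty,0]$. Hence $Y$ is distributed as a sum of independent Bernoulli variables, and $\E(1-y)^Y\le e^{-y\E Y}$ for $0\le y\le1$. By symmetry, given $Y$, the probability that none of $z_1,\dots,z_n$ lies outside $S$ is at most $(1-n/N)^Y$. Therefore, by \eqref{eq-out},
$$\Pi_N^{(n)}(S^n)\le e^{-n\E Y/N}\le e^{-cn/\sqrt N},$$
whereas $\sigma^{\otimes n}(S^n)=1$.
\end{proof}

\begin{proof}[Proof of the optimality of the exponent in Theorem \ref{thm-I}{\rm(b)}]
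For $\alpha=2$, this follows from (c). For $\alpha<2$, we may increase $\alpha$ slightly and assume that it is not an integer.

Let $h_k=2^{-k^2}$. For each large $k$, choose a set $\mathcal A_k$ of $\asymp4^{-k}h_k^{-2}$ points, in such a way that all the disks $D(a,3h_k)$, with $a\in\mathcal A_k$ and $k$ varying, are disjoint and contained in $\D$. Fix $\chi\in C_c^\infty(D(0,\frac12))$ with $\chi\ge0$ and $\chi=1$ on $D(0,\frac14)$, and put
$$g(z)=c_0\sum_k\sum_{a\in\mathcal A_k}h_k^\alpha\,\chi\Big(\frac{z-a}{h_k}\Big),\qquad U(z)=\frac1\pi\int\log|z-w|^2g(w)\,\diff A(w),$$
where $c_0$ is chosen so that $\int g\,\diff A=\pi\tau$. Then $g\in C^\alpha$, and by Schauder's estimate, $\Phi=U+(|z|^2-1)_+^5$ belongs to $C^{2+\alpha}$. For this potential, $\check\Phi=U$ and $\diff\sigma=g\,\diff A/(\pi\tau)$.

Given $k$, choose $N$ with $1\le Nh_k^{2+\alpha}\le2$. For $a\in\mathcal A_k$, let $F(\zeta)=h_k^2\rho_N(a+h_k\zeta)$ on $D(0,3)$. The same rescaling turns the density of $N\sigma$ into $c_1\chi$, with $c_1\asymp1$, and $\Delta\log F\ge-C$ by \eqref{eq-logsub}. If $\int|F-c_1\chi|\,\diff A$ were smaller than a suitable constant, then $F$ would have bounded integral and would exceed $c_1/2$ somewhere in $D(0,\frac14)$, while its integral over $\{\frac12<|\zeta|<1\}$ would be small. This is impossible by Lemma \ref{lem-jensen}. Summing over $a\in\mathcal A_k$, we obtain
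$$\big\|\Pi_N^{(1)}-\sigma\big\|\ge\frac{c\,4^{-k}h_k^{-2}}N\ge c\,4^{-k}h_k^\alpha=N^{-\alpha/(2+\alpha)-o(1)},\qquad k\to+\infty.$$
This completes the proof of Theorem \ref{thm-I}.
\end{proof}

\begin{ex}
Let $\Phi(z)=|z|^2$, so that $S$ is the disk $|z|\le\sqrt\tau$. There is no Taylor remainder, and we may take $r=d(z)$ in \eqref{eq-rho}. For $0<\beta\le2$, we get
$$\rho_N(z)\ge\frac m\pi-\frac{C(\beta)}{(\sqrt\tau-|z|)^2},\qquad|z|<\sqrt\tau.$$

Now let $\beta>0$ be arbitrary, and keep the Gaussian measure $\diff\mu=e^{-|z|^2}\diff A$ fixed. The difference of two independent samples from $\mu/\pi$ has the law of $\sqrt2$ times one sample. Hence $Z_2[\mu]=2^{\beta/2}Z_1[\mu]\int|z|^\beta\diff\mu$, and by \eqref{eq-KZ},
$$\frac{K_{2,\mu}(0)}{K_{1,\mu}(0)}=2^{1-\beta/2}.$$
For $\beta>2$, this ratio is less than $1$, so $\Gamma_1^{(1)}\le\Gamma_2^{(1)}$ fails near the origin. The inequality $\Gamma_2^{(2)}\le(\Gamma_2^{(1)})^{\otimes2}$ fails as well. Indeed, by continuity it would give \eqref{eq-ray} for $N=2$, and letting $a\to\infty$ would then give $K_{1,\mu}\le K_{2,\mu}$. Thus the quantum Hele-Shaw flow is monotone in all external fields precisely when $\beta\le2$.
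\end{ex}

\end{document}
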